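\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{{\bf Boundary entropy, infrared limits and compactness of $D$-branes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
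\maketitle

\begin{abstract}
We show that the boundary entropy of a unitary two-dimensional conformal
field theory with discrete spectrum has a lower bound depending only on
the bulk theory. The bound holds for all unitary boundary conditions,
conformal or not, at all temperatures. We show that every such boundary
condition has infrared limits, and that all of these limits are conformal
and satisfy Cardy's condition. This answers two questions of Friedan and
Konechny. We also prove that the conformal boundary states of bounded
entropy form a compact space, and we obtain a uniform bound on the graded
dimensions of their open-string vertex algebras. The bulk theory need not
be rational and the boundary conditions need not preserve any extended
symmetry. The results rest on one inequality, which bounds a boundary
state by its vacuum component.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

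In this paper, we study the collection of all boundary conditions of a
given two-dimensional conformal field theory. For unitary theories with
discrete spectrum, we prove that the boundary entropy is bounded below,
that every boundary renormalization group flow accumulates in the infrared
on conformal boundary conditions, and that the conformal boundary
conditions ($D$-branes) of bounded entropy form a compact space.

Huang and Kong introduced open-string vertex algebras in \cite{HK1} as
algebras of boundary fields, with the aim of constructing and classifying
open-closed conformal field theories. Boundary conditions which preserve a
rational chiral algebra are now well understood by means of tensor
categories (see \cite{C}, \cite{FRS}, \cite{HK1} and \cite{K}). Two of the
motivations given in \cite{HK1} lie outside that setting. One is the study
of $D$-branes in sigma models, which are in general irrational. The other
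is Moore's proposal \cite{M} for a $K$-theory of open strings, in which
branes joined by renormalization group flows represent the same class. In
these problems there is no finite list of modules to work with, and no
classification is in sight. Even the bulk theories have been classified
only up to central charge $1$ (see \cite{EL} for $c=1$). One therefore
needs a priori control of the space of all boundary conditions.

The basic function on this space is the boundary entropy of Affleck and
Ludwig \cite{AL}. At inverse temperature $\beta$, a boundary condition
defines a closed-string state $B_{\beta}$. If $g(\beta)$ is its vacuum
component, the boundary entropy is
$$s(\beta)=\left(1-\beta\frac{d}{d\beta}\right)\log g(\beta).$$
For a conformal boundary condition $g$ is a constant, proportional to the
mass of the $D$-brane \cite{HKMS}. Friedan and Konechny showed in
\cite{FK1} that $s$ decreases along the flow, that is, as $\beta$
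increases. They asked whether $s$ is always bounded below, and whether the
boundary always becomes conformal as $\beta\to\infty$. Partial results on
both questions are in \cite{FK2}.

To our knowledge, the first question has been open even for conformal
boundary conditions. For these, Friedan, Konechny and Schmidt-Colinet
\cite{FKS} obtained a lower bound on $g$ when $c\ge 1$ and the lowest
nonzero bulk dimension exceeds $(c-1)/12$. This hypothesis fails, for
example, for sigma models at large volume. Further bounds under spectral
assumptions were found by Collier, Maz\'{a}\v{c} and Wang \cite{CMW}, and
by Meineri and Radhakrishnan \cite{MR}, who studied numerically the annulus
together with two-point functions on the disk and four-point functions on
the sphere.

Let $F$ be a unitary theory of central charge $c$ with discrete spectrum,
and let $\dd=L(0)+\bar{L}(0)$. Our main estimate (Theorem \ref{harnack})
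says that there is a constant $C_{F}$ such that
\begin{equation}\label{intro-1}
\|e^{-t\dd}B_{\beta}\|\le C_{F}\,e^{\pi^{2}c/12t}\,g(\beta)
\end{equation}
for every unitary boundary condition and all $\beta, t>0$. The constant is
explicit and involves only the bulk fields of dimension at most
$\frac{c}{2}+2$. From (\ref{intro-1}) we deduce that
$$s(\beta)\ge -2\log C_{F}-\frac{c}{4}$$
(Theorem \ref{entropy}). We then show that, after a shift of the zero of
energy, the states $B_{\beta}$ have limit points as $\beta\to\infty$, and
that each limit point is a conformal boundary condition with a discrete
open-string spectrum (Theorem \ref{infrared}). Thus both questions have
affirmative answers. We also show that the conformal boundary states with
$g\le G$ form a compact set and that the infimum of the entropy is
attained (Theorem \ref{compact}), and we bound the graded dimensions of
all the corresponding open-string vertex algebras (Corollary \ref{count}).

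The proof of (\ref{intro-1}) has two steps. Positivity in the open channel
limits the Casimir force between two boundaries. This is a thermal version
of the quantum energy inequalities of \cite{Fl} and \cite{FH}, and it
implies that the light components of $B_{\beta}$ control the heavy ones.
Separating light from heavy states is a familiar device; see \cite{FKS}
and \cite{HKS}. The second step is that, by reflection positivity on the
disk, each light component of $B_{\beta}/g(\beta)$ is bounded, up to a
small error, by a multiple of the {\it square root} of the norm of this
state. The two inequalities together bound the norm.

We do not prove that the infrared limit point is unique. Our limits have
open-string spaces on which the Virasoro algebra and all bulk fields act,
but we do not construct products of boundary fields on these spaces.

The paper is organized as follows. Section 1 contains the definitions. In
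Section 2, we bound the Casimir force, and in Section 3, we prove
(\ref{intro-1}). In Section 4, we derive the monotonicity theorem of
\cite{FK1} from our axioms, prove the lower bound and analyze the case of
constant entropy. Infrared limits and compactness are treated in
Section 5. In Section 6, we give the consequences for open-string vertex
algebras.

Inner products are linear in the second variable. We write $w=x+i\tau$ for
a point of a cylinder, where $x$ is the position on the open string and
$\tau$ is Euclidean time. We shall always use the notation
$$\kappa=\frac{2\pi}{\beta},\qquad \gamma_{n}=\frac{c}{12}(n^{3}-n),\qquad
\Gamma(u)=\frac{c}{32\sinh^{4}(u/2)}.$$
Note that $\Gamma(u)=\sum_{n\ge 1}\gamma_{n}e^{-nu}$ when $\re u>0$.

\section{Definitions and basic properties}

In this section, we specify our bulk theories and boundary conditions. We
use only the basic properties of full field algebras, for which see
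\cite{HK2}.

Let $(F, m, \one, \omega, \bar{\omega})$ be a conformal full field algebra
with both central charges equal to $c$. So $F$ has two commuting Virasoro
actions $L(n)$ and $\bar{L}(n)$, the operators $L(0)$ and $\bar{L}(0)$ are
diagonalizable, and the eigenvalues of $L(0)-\bar{L}(0)$ (the {\it spins})
are integers. Let $\dd=L(0)+\bar{L}(0)$ and let $\overline{F}$ be the
algebraic completion of $F$. For $v_{1}, \dots, v_{n}\in F$ and distinct
$z_{1}, \dots, z_{n}\in \C^{\times}$, define a map from $F$ to
$\overline{F}$ by
$$M(v_{1}, \dots, v_{n}; z_{1}, \dots, z_{n})u
=m_{n+1}(v_{1}, \dots, v_{n}, u; z_{1}, \dots, z_{n}, 0).$$
These maps are symmetric in the insertions, covariant under scalings and
rotations, and multiplicative in radial order. For $n=1$ we obtain the
full vertex operator $\Y(v; z)$, which satisfies
\begin{equation}\label{creation}
\Y(v; z)\one=e^{zL(-1)+\bar{z}\bar{L}(-1)}v.
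\end{equation}

\begin{defn}\label{bulk}
{\rm We call $F$ a {\it compact unitary conformal field theory} if the
following conditions hold:
\begin{enumerate}
\item {\it Unitarity}: $F$ has an inner product, with $\|\one\|=1$, for
which both Virasoro actions are unitary, and an antilinear involution
$\theta$ which fixes $\one$ and commutes with all $L(n)$ and $\bar{L}(n)$.
\item {\it Discreteness}: The kernel of $\dd$ is $\C\one$, and for every
$\Delta$ the eigenvectors of $\dd$ with eigenvalues at most $\Delta$ span
a finite-dimensional space $F_{\le \Delta}$.
\item {\it Boundedness}: If $r<|z_{j}|<R$ for all $j$, then the operator
$$R^{-\dd}M(v_{1}, \dots, v_{n}; z_{1}, \dots, z_{n})r^{\dd}$$
is bounded and depends norm-continuously on $z_{1}, \dots, z_{n}$.
\end{enumerate}}
\end{defn}

The last condition says that an annulus with punctures acts by a bounded
operator, as in Segal's axioms \cite{S}. We shall use the energy bound of
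Goodman and Wallach \cite{GW}, which follows from unitarity: There is a
constant $C$ such that
\begin{equation}\label{gw}
\|L(n)u\|+\|\bar{L}(n)u\|\le C(1+|n|)^{3/2}\|(1+\dd)u\|
\end{equation}
for $u\in F$ and $n\in \Z$.

For $B\in \overline{F}$ and $t>0$, let $\|B\|_{t}=\|e^{-t\dd}B\|$. Let
$\mathcal{S}$ be the Fr\'{e}chet space of those $B$ for which all these
norms are finite. Since the operators $e^{-t\dd}$ are compact, bounded
subsets of $\mathcal{S}$ are relatively compact.

Fields are transferred to the cylinder $\C/i\beta\Z$ as in \cite{Z}. The
symbol $v(w)$ denotes the insertion of the vector
$e^{\kappa wL(0)+\kappa\bar{w}\bar{L}(0)}\,\mathcal{U}\kappa^{\dd}v$ at the
point $e^{\kappa w}$. Here $\mathcal{U}$ implements the change of local
coordinate $w\mapsto e^{w}-1$. It is invertible, commutes with $\theta$,
fixes primary vectors, and subtracts $\frac{c}{24}\one$ from $\omega$ and
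from $\bar{\omega}$. In particular, the insertions of $\omega$ and
$\bar{\omega}$ at $w$ are
$$T(w)=\kappa^{2}\Big(\sum_{n\in \Z}L(n)e^{-n\kappa w}-\frac{c}{24}\Big),
\quad
\bar{T}(w)=\kappa^{2}\Big(\sum_{n\in \Z}\bar{L}(n)e^{-n\kappa\bar{w}}
-\frac{c}{24}\Big).$$
For $X=v_{1}(w_{1})\cdots v_{n}(w_{n})$, we write $M(X)$ for the
corresponding map from $F$ to $\overline{F}$.

\begin{defn}\label{bc}
{\rm A {\it unitary boundary condition} for $F$ consists of the following
data:
\begin{enumerate}
\item For each $\beta>0$, a {\it boundary state} $B_{\beta}\in \mathcal{S}$
of spin $0$ such that $g(\beta)=\langle B_{\beta}, \one\rangle>0$.
\item For each $\ell>0$, a Hilbert space with a self-adjoint operator
$H=H_{\ell}$ such that $e^{-\sigma H}$ is of trace class for $\sigma>0$.
\item For each $\ell>0$, $v\in F$ and $-\ell<x<0$, a sesquilinear form
$v^{O}(x)$ on the span of the eigenvectors of $H$. It is linear in $v$,
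its adjoint is $(\theta v)^{O}(x)$, and $e^{-\sigma H}v^{O}(x)e^{-\sigma H}$
is a Hilbert-Schmidt operator for $\sigma>0$.
\end{enumerate}
For $X=v_{1}(w_{1})\cdots v_{n}(w_{n})$ with $-\ell<x_{j}<0$, let
$$\A_{\beta, \ell}(X)=e^{c\kappa\ell/12}
\langle B_{\beta}, M(X)e^{-\kappa\ell\dd}B_{\beta}\rangle.$$
We require {\it open-closed duality}: For $n\ge 0$ and
$\beta>\tau_{1}>\cdots>\tau_{n}>0$,
\begin{equation}\label{duality}
\A_{\beta, \ell}(X)=\Tr\, e^{-(\beta-\tau_{1})H}v_{1}^{O}(x_{1})
e^{-(\tau_{1}-\tau_{2})H}\cdots v_{n}^{O}(x_{n})e^{-\tau_{n}H}.
\end{equation}
The boundary condition is {\it conformal} if $B_{\beta}=B$ is independent
of $\beta$ and
\begin{equation}\label{gluing}
(L(n)-\bar{L}(-n))B=0\qquad \mbox{for all } n\in \Z.
\end{equation}}
\end{defn}

By the boundedness condition, $\A_{\beta, \ell}(X)$ is well defined and is
continuous in the points $w_{j}$ and in $B_{\beta}\in \mathcal{S}$. For
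$n=0$, (\ref{duality}) reads
\begin{equation}\label{partition}
Z(\beta, \ell):=\Tr\, e^{-\beta H_{\ell}}
=e^{c\kappa\ell/12}\|B_{\beta}\|_{\kappa\ell/2}^{2}.
\end{equation}

\begin{rema}\label{osva}
{\rm The definition describes a quantum system on an interval of length
$\ell$, with a boundary condition at one end and its mirror image at the
other. This is the setting of \cite{AL} and \cite{FK1}, and nothing is
assumed about the ultraviolet limit $\beta\to 0$. In a unitary open-closed
conformal field theory whose boundary fields form a grading-restricted
conformal open-string vertex algebra $V$ in the sense of \cite{HK1}, the
Hilbert space is the completion of $V$, we have
$H_{\ell}=\frac{\pi}{\ell}(L(0)-\frac{c}{24})$, and (\ref{duality}) is
Cardy's condition \cite{C} with bulk insertions.}
\end{rema}

We shall write
$$b_{\beta}=\frac{B_{\beta}}{g(\beta)},\qquad
\langle X\rangle_{\beta, \ell}=\frac{\A_{\beta, \ell}(X)}{Z(\beta, \ell)},
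\qquad \langle X\rangle_{\beta}=\langle b_{\beta}, M(X)\one\rangle.$$
A semicolon denotes a connected correlation function, so that
$\langle X; X'\rangle=\langle XX'\rangle-\langle X\rangle\langle X'\rangle$.
For $w=x+i\tau$ with $0<\tau<\sigma$, we have the Hilbert-Schmidt operator
$$e(\sigma; v, w)=e^{-(\sigma-\tau)H}v^{O}(x)e^{-\tau H}.$$

\begin{prop}\label{basic}
A unitary boundary condition has the following properties:
\begin{enumerate}
\item For $\lambda>0$ and $\mu\in \R$, the families $B_{\lambda\beta}$ and
$e^{-\mu\beta}B_{\beta}$ are also the boundary states of unitary boundary
conditions.
\item We have
\begin{equation}\label{gram}
\Tr\, e(\sigma; v, w)^{*}e(\sigma; v', w')
=\A_{2\sigma, \ell}((\theta v)(\bar{w})\,v'(w')).
\end{equation}
In particular, $e(\sigma; v, w)$ is continuous in $w$.
\item Let $b=b_{\beta}$. For $z, z'$ in the open upper half of the unit
disk and $v, v'\in F$, put
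$N(v, z)=\langle b, M(\theta v, v; \bar{z}, z)\one\rangle$. Then
\begin{align}
|\langle b, \Y(v; z)\one\rangle|^{2}&\le N(v, z),\label{rp1}\\
|\langle b, M(\theta v, v'; \bar{z}, z')\one\rangle|^{2}
&\le N(v, z)N(v', z').\label{rp2}
\end{align}
\end{enumerate}
\end{prop}
\pf
For the first family in Part 1, use the operators $\lambda H_{\lambda\ell}$
and the forms $(\lambda^{\dd}v)^{O}(\lambda x)$. For the second, use
$H_{\ell}+2\mu$. Part 2 is (\ref{duality}) with $n=2$,
$\tau_{1}=2\sigma-\tau$ and $\tau_{2}=\tau'$.

For fixed $r>0$, the vector $r^{-\dd}e^{-\kappa\ell\dd}b$ tends to $\one$
as $\ell\to\infty$. Hence
$\langle X\rangle_{\beta, \ell}\to\langle X\rangle_{\beta}$. Apply the
Cauchy-Schwarz inequality to the operators $e^{-\beta H/2}$ and
$e(\beta/2; v, w)$, and let $\ell\to\infty$. Every insertion at
$z=e^{\kappa w}$ has the form $v(w)$ for some $v$, and
$(\theta v)(\bar{w})$ is the insertion at $\bar{z}$ of the image under
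$\theta$ of the vector inserted at $z$. This gives Part 3.
\epfv

\section{A bound on the Casimir force}

In this section, we show that the norms $\|B_{\beta}\|_{t}$ for different
$t$ are comparable, with constants depending only on $c$. From now on, $F$
is a compact unitary conformal field theory.

\begin{prop}\label{casimir}
Let $B=B_{\beta}$ be a boundary state of a unitary boundary condition. For
$t>0$, let $\psi$ be the unit vector proportional to $e^{-t\dd/2}B$ and let
$E(t)=\langle \psi, L(0)\psi\rangle$. Then
$$E(t)\le \frac{c}{24}\left(1+\frac{4\pi^{2}}{t^{2}}\right).$$
\end{prop}
\pf
After rescaling we may assume that $\beta=2\pi$. Take $\ell=t$ and put
$p=E(t)-\frac{c}{24}$. Since $B$ has spin $0$, the only products of two
modes which contribute to $\langle T(w)T(w')\rangle_{2\pi, t}$ are the
products $L(n)L(-n)$. By the Virasoro relations, for $\re w>\re w'$ this
correlation function equals $G(w-w')$, where
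\begin{equation}\label{G}
G(u)=\Gamma(u)+\frac{E(t)}{2\sinh^{2}(u/2)}
+\Big\|\Big(L(0)-\frac{c}{24}\Big)\psi\Big\|^{2}
+2\sum_{n\ge 1}\|L(n)\psi\|^{2}\cosh nu.
\end{equation}
The operator $L(n)$ annihilates the components of $B$ on which $\dd<2n$.
So by (\ref{gw}), $\|L(n)\psi\|^{2}=O(e^{-2nt'})$ for every $t'<t$, and the
last series converges for $|\re u|<t$. By symmetry and continuity,
(\ref{G}) gives the correlation function for all distinct $w, w'$.
Expanding the first two terms, we obtain
$$G(u)=\frac{c}{2u^{4}}+\frac{2p}{u^{2}}+G_{0}(u),$$
where $G_{0}$ is even and is holomorphic near the interval $(-t, t)$.

Let $f$ be a real smooth function with compact support in $(-t, 0)$. For
$0<\sigma<2\pi$, put
$$\Phi(\sigma)=\iint f(x)f(x')G(x-x'+i\sigma)\,dx\,dx'.$$
Let $E_{j}$ be the eigenvalues of $H$, and let $a_{jk}$ be the matrix
elements of the Hermitian form $\int f(x)\omega^{O}(x)dx$ in an orthonormal
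eigenbasis. By (\ref{duality}),
$$\Phi(\sigma)=\frac{1}{Z(2\pi, t)}\sum_{j, k}|a_{jk}|^{2}
e^{-(2\pi-\sigma)E_{j}-\sigma E_{k}}.$$
So $\Phi$ is convex and $\Phi(\sigma)=\Phi(2\pi-\sigma)$. Hence
$\Phi'(\sigma)\le 0$ for $0<\sigma<\pi$.

On the other hand, for real $y$ and $\sigma>0$ we have
$$\frac{1}{(y+i\sigma)^{2}}=-\int_{0}^{\infty}\lambda
e^{i\lambda(y+i\sigma)}d\lambda,\qquad
\frac{1}{(y+i\sigma)^{4}}=\frac{1}{6}\int_{0}^{\infty}\lambda^{3}
e^{i\lambda(y+i\sigma)}d\lambda.$$
Thus, with $\hat{f}(\lambda)=\int f(x)e^{i\lambda x}dx$,
$$\Phi(\sigma)=\int_{0}^{\infty}\Big(\frac{c}{12}\lambda^{3}-2p\lambda\Big)
|\hat{f}(\lambda)|^{2}e^{-\lambda\sigma}d\lambda+\Phi_{0}(\sigma).$$
The contribution $\Phi_{0}$ of $G_{0}$ is smooth and even near $\sigma=0$,
so $\Phi_{0}'(0)=0$. Letting $\sigma\to 0$ in $\Phi'(\sigma)\le 0$ and using
Plancherel's theorem, we obtain
$$2p\int f'(x)^{2}dx\le \frac{c}{12}\int f''(x)^{2}dx.$$
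The function $1-\cos(2\pi x/t)$ and its derivative vanish at both ends of
$[-t, 0]$, so it is a limit of such functions $f$ in the Sobolev space
$H^{2}$. It gives $p\le \frac{c}{24}(2\pi/t)^{2}$.
\epfv

\begin{cor}\label{doubling}
For $0<t_{1}<t_{2}$,
$$\|B_{\beta}\|_{t_{1}}\le \|B_{\beta}\|_{t_{2}}
\exp\left(\frac{c}{12}\Big(t_{2}-t_{1}+\frac{\pi^{2}}{t_{1}}
-\frac{\pi^{2}}{t_{2}}\Big)\right).$$
In particular, $\|B_{\beta}\|_{1}\le e^{c/2}\|B_{\beta}\|_{2}$, and
$\|B_{\beta}\|_{t}\le e^{\pi^{2}c/12t}\|B_{\beta}\|_{2}$ for all $t>0$.
\end{cor}
\pf
We have $-\frac{d}{dt}\log \|B_{\beta}\|_{t}=2E(2t)\le
\frac{c}{12}(1+\pi^{2}/t^{2})$. Integrate this inequality. The last
assertions follow from $2<\pi^{2}/2<5$ and the fact that
$\|B_{\beta}\|_{t}$ is nonincreasing in $t$.
\epfv

\section{A uniform bound on boundary states}

In this section, we prove our main estimate. We first define the constant
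which appears in it.

Let $\Delta_{0}=\frac{c}{2}+2$, and let $u_{1}, \dots, u_{k}$ be an
orthonormal basis of $F_{\le \Delta_{0}}$ consisting of eigenvectors of
$\dd$. By (\ref{creation}),
$\|e^{\dd}(\Y(u_{j}; i\delta)\one-u_{j})\|^{2}$ is a power series in
$\delta$ with nonnegative coefficients and no constant term. By the
boundedness condition, it converges for $0<\delta<e^{-1}$. So we can fix
$\delta$ in this interval such that
\begin{equation}\label{delta}
\sum_{j=1}^{k}\|e^{\dd}(\Y(u_{j}; i\delta)\one-u_{j})\|\le e^{-\Delta_{0}}.
\end{equation}
Put
$$A_{j}=\|e^{\dd}M(\theta u_{j}, u_{j}; -i\delta, i\delta)\one\|,\qquad
C_{F}=4e^{c/2}\Big(\sum_{j=1}^{k}A_{j}^{1/2}\Big)^{2}.$$
These numbers are finite, again by the boundedness condition, and no
boundary condition enters into their definition. In physical terms,
$A_{j}^{2}$ is a four-point function on the sphere.

\begin{thm}\label{harnack}
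For every unitary boundary condition and every $\beta>0$, we have
$\|B_{\beta}\|_{2}\le C_{F}\,g(\beta)$. Moreover, for all $t>0$,
$$\|B_{\beta}\|_{t}\le C_{F}\,e^{\pi^{2}c/12t}\,g(\beta).$$
Thus all normalized boundary states $b_{\beta}$ lie in one compact subset
of $\mathcal{S}$.
\end{thm}
\pf
Let $b=b_{\beta}$. Separating the component of $b$ in $F_{\le \Delta_{0}}$
from the rest, we have
$$\|b\|_{2}\le e^{-\Delta_{0}}\|b\|_{1}
+\sum_{j=1}^{k}|\langle b, u_{j}\rangle|.$$
By (\ref{delta}), replacing each $u_{j}$ by $\Y(u_{j}; i\delta)\one$
changes the sum by at most $e^{-\Delta_{0}}\|b\|_{1}$. By (\ref{rp1}),
$$|\langle b, \Y(u_{j}; i\delta)\one\rangle|^{2}
\le \langle b, M(\theta u_{j}, u_{j}; -i\delta, i\delta)\one\rangle
\le A_{j}\|b\|_{1}.$$
Combining these inequalities with Corollary \ref{doubling}, we obtain
\begin{align*}
\|b\|_{2}&\le 2e^{-\Delta_{0}}\|b\|_{1}
+\|b\|_{1}^{1/2}\sum_{j=1}^{k}A_{j}^{1/2}\\
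&\le 2e^{-2}\|b\|_{2}+e^{c/4}\|b\|_{2}^{1/2}\sum_{j=1}^{k}A_{j}^{1/2}.
\end{align*}
Since $\|b\|_{2}$ is finite and $2e^{-2}<\frac{1}{2}$, this gives
$\|b\|_{2}\le C_{F}$. The bound for general $t$ follows from
Corollary \ref{doubling}.
\epfv

\begin{cor}\label{renyi}
For every unitary boundary condition and every $\beta>0$,
$$2\log g(\beta)-\log g(2\beta)\ge -2\log C_{F}-\frac{c}{4}.$$
In particular, every conformal boundary condition has
$g\ge C_{F}^{-2}e^{-c/4}$.
\end{cor}
\pf
Choose $\ell$ such that $\kappa\ell=4$. Since $Z(\beta, \ell)$ is the trace
of the positive operator $e^{-\beta H}$, we have
$Z(2\beta, \ell)\le Z(\beta, \ell)^{2}$. So by (\ref{partition}) and
Theorem \ref{harnack},
$$e^{c/6}g(2\beta)^{2}\le Z(2\beta, \ell)\le Z(\beta, \ell)^{2}
\le e^{2c/3}C_{F}^{4}\,g(\beta)^{4}.$$
Now take logarithms.
\epfv

\section{The boundary entropy}

In this section, we prove that the boundary entropy is nonincreasing and
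bounded below, and that it is constant only in the conformal case. The
monotonicity is due to Friedan and Konechny \cite{FK1}, and the idea of
integrating the two-point function of the boundary energy against
$1-\cos \kappa\tau$ is theirs. Our axioms do not provide a boundary energy
operator. We replace it by the difference between $H$ and the energy in
the interior of a long interval, and we use Theorem \ref{harnack} to
control the limit $\ell\to\infty$.

Fix a unitary boundary condition, $a>0$ and $u\in (0, 2\pi)$. All error
terms in this section are uniform for $\beta$ in compact subsets of
$(0, \infty)$.

\begin{lemma}\label{cluster}
Fix $v, v'\in F$. Let $X$ be $v(w)$ or $v(w)v'(w')$, where
$\im (w'-w)=u/\kappa$ and the real parts $x, x'$ lie in $[-\ell+a, -a]$.
Then $\langle X\rangle_{\beta, \ell}$ is bounded, and there exists $\nu>0$
such that the following hold uniformly in $x$, $x'$ and $\ell$:
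\begin{enumerate}
\item If the points have distance at least $R$ from the line $\re w=-\ell$,
then
$$\langle X\rangle_{\beta, \ell}=\langle X\rangle_{\beta}+O(e^{-\nu R}).$$
\item If they have distance at least $R$ from the line $\re w=0$, and
$X+\ell$ is the translate of $X$ by $\ell$, then
$$\langle X\rangle_{\beta, \ell}=\langle \one, M(X+\ell)b_{\beta}\rangle
+O(e^{-\nu R}).$$
\item $\langle v(w); v'(w')\rangle_{\beta, \ell}=O(e^{-\nu|x-x'|})$.
\end{enumerate}
\end{lemma}
\pf
Enclose the insertions in subcylinders of bounded length at distance at
least $a/2$ from the ends, using one subcylinder for both points if
$|x-x'|\le a$. By the boundedness condition and scale covariance, these
subcylinders give uniformly bounded operators. The vectors at the two ends
are uniformly bounded by Theorem \ref{harnack}. Each remaining piece gives
an operator $e^{-t\dd}$, which differs from the projection onto $\C\one$ by
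at most $e^{-t\Delta_{1}}$ in norm, where $\Delta_{1}$ is the least
positive eigenvalue of $\dd$. Also
$\|b_{\beta}\|^{2}_{\kappa\ell/2}=1+O(e^{-\nu\ell})$. Replacing the operator
next to one end by the projection gives Part 1 or Part 2. Replacing the
operator between the two insertions, and applying Parts 1 and 2 to the two
resulting factors, gives Part 3.
\epfv

Let $\rho_{n}(\beta)=\langle b_{\beta}, L(-n)\bar{L}(-n)\one\rangle$ for
$n\ge 1$. We have $\rho_{1}=\gamma_{1}=0$, and by Theorem \ref{harnack},
$\rho_{n}=O(e^{nt})$ for every $t>0$, uniformly in $\beta$. Since
$b_{\beta}$ has spin $0$,
\begin{equation}\label{half-line}
\begin{split}
\langle T(w); T(w')\rangle_{\beta}&=\kappa^{4}\Gamma(\kappa(w-w')),\\
\langle \bar{T}(w); \bar{T}(w')\rangle_{\beta}
&=\kappa^{4}\Gamma(\kappa(\bar{w}-\bar{w}')),\\
\langle T(w); \bar{T}(w')\rangle_{\beta}
&=\kappa^{4}\sum_{n\ge 1}\rho_{n}e^{n\kappa(w+\bar{w}')}.
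\end{split}
\end{equation}
By (\ref{gram}), $\langle T(\bar{w})\bar{T}(w)\rangle_{\beta}$ and
$\langle \bar{T}(\bar{w})T(w)\rangle_{\beta}$ are complex conjugates. Hence
the numbers $\rho_{n}$ are real.

The energy density of the open string is the insertion
$\varepsilon(w)=-\frac{1}{2\pi}(T(w)+\bar{T}(w))$ of the vector
$\varepsilon=-\frac{1}{2\pi}(\omega+\bar{\omega})$. Put
$$\E(\tau)=\int_{-\ell+a}^{-a}\varepsilon(x+i\tau)\,dx.$$
Its expectation $\langle \E\rangle_{\beta, \ell}$ is independent of $\tau$
and is smooth in $\beta$ by (\ref{duality}). For $\tau=u/2\kappa$, consider
the Hilbert-Schmidt operator
\begin{equation}\label{zeta}
\zeta=\big(H+\partial_{\beta}\log Z+\langle \E\rangle_{\beta, \ell}\big)
e^{-\beta H/2}-\int_{-\ell+a}^{-a}e(\beta/2; \varepsilon, x+i\tau)\,dx.
\end{equation}
The variance of $H$ is $\partial_{\beta}^{2}\log Z$, and its covariance
with $\E$ is $-\partial_{\beta}\langle \E\rangle_{\beta, \ell}$. So by
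(\ref{gram}),
\begin{equation}\label{K}
K_{\ell}(\beta, u):=\frac{\Tr \zeta^{*}\zeta}{Z}
=\partial_{\beta}^{2}\log Z+2\partial_{\beta}\langle \E\rangle_{\beta, \ell}
+\langle \E(-\tau); \E(\tau)\rangle_{\beta, \ell}.
\end{equation}

\begin{prop}\label{limit-K}
The functions $g$ and $\rho_{n}$ are continuous. As $\ell\to\infty$, the
nonnegative functions $\frac{1}{2}K_{\ell}(\cdot, u)$ converge as
distributions in $\beta$ to
\begin{equation}\label{k}
k_{a}(\beta, u)=(\log g)''+\frac{\pi ca}{3\beta^{3}}+r_{a}(\beta, u),
\end{equation}
where
\begin{align*}
r_{a}(\beta, u)&=\frac{2}{\beta^{2}}\Big(\sum_{n\ge 1}
\frac{\rho_{n}}{n^{2}}e^{-2n\kappa a}\cos nu-\frac{c}{12}\Lambda(u)\Big),\\
\Lambda(u)&=-\frac{1}{4\sin^{2}(u/2)}+\log (2\sin (u/2)).
\end{align*}
\end{prop}
\pf
By (\ref{partition}), Theorem \ref{harnack} and Lemma \ref{cluster},
\begin{equation}\label{asymp-1}
\log Z=2\log g+\frac{\pi c\ell}{6\beta}+o(1),\qquad
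\langle \E\rangle_{\beta, \ell}=\frac{\pi c(\ell-2a)}{6\beta^{2}}+o(1).
\end{equation}
We claim that, up to an error exponentially small in $\ell$, the function
$\langle \varepsilon(x-i\tau); \varepsilon(x'+i\tau)\rangle_{\beta, \ell}$
is equal to
$$\frac{\kappa^{4}}{2\pi^{2}}\Big(\re \Gamma(\kappa(x-x')+iu)
+\sum_{n\ge 1}\rho_{n}\big(e^{n\kappa(x+x')}+e^{-n\kappa(2\ell+x+x')}\big)
\cos nu\Big).$$
If $|x-x'|>\ell/4$, both expressions are exponentially small. Otherwise
both points have distance at least $3\ell/8$ from one of the ends. We then
use Lemma \ref{cluster} together with (\ref{half-line}), or with the
corresponding formulas at the other end, whose coefficients are
$\langle \one, L(n)\bar{L}(n)b_{\beta}\rangle=\rho_{n}$. This proves the
claim.

The function $\Lambda(u)$ is the Abel sum of
$\sum_{n\ge 1}(n-\frac{1}{n})\cos nu$, and
$$\int_{-\infty}^{\infty}\Gamma(y+iu)\,dy=\frac{c}{12},\qquad
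\re \int_{0}^{\infty}y\,\Gamma(y+iu)\,dy=\frac{c}{12}\Lambda(u).$$
(For the first integral, move the contour to $u=\pi$.) Integrating over
$x$ and $x'$, we obtain
\begin{equation}\label{asymp-2}
\langle \E(-\tau); \E(\tau)\rangle_{\beta, \ell}
=\frac{\pi c(\ell-2a)}{3\beta^{3}}+2r_{a}(\beta, u)+o(1).
\end{equation}
The left-hand sides of (\ref{asymp-1}) and (\ref{asymp-2}) are continuous
in $\beta$ by (\ref{duality}). So $g$ and $r_{a}(\cdot, u)$ are continuous.
When we substitute (\ref{asymp-1}) and (\ref{asymp-2}) into (\ref{K}), the
terms proportional to $\ell$ cancel, and we obtain (\ref{k}).

Finally, the mean of $\Lambda(u)(1-\cos nu)$ over $(0, 2\pi)$ is
$-\frac{n}{2}+\frac{1}{2n}$. Therefore
\begin{equation}\label{mean}
\frac{1}{2\pi}\int_{0}^{2\pi}r_{a}(\beta, u)(1-\cos nu)\,du
=\frac{\gamma_{n}-\rho_{n}e^{-2n\kappa a}}{n^{2}\beta^{2}}.
\end{equation}
The integrand is bounded, so $\rho_{n}$ is continuous.
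\epfv

\begin{thm}\label{entropy}
For every unitary boundary condition, $\log g$ is convex. The boundary
entropy $s=\log g-\beta(\log g)'$, defined using the right derivative, is
nonincreasing, and for all $\beta>0$,
$$s(\beta)\ge -2\log C_{F}-\frac{c}{4}.$$
\end{thm}
\pf
We have $k_{a}\ge 0$ and $0\le 1-\cos nu\le n^{2}(1-\cos u)$. Integrate
$k_{a}$ against these functions of $u$, use (\ref{mean}) and
$\rho_{1}=\gamma_{1}=0$, and let $a\to 0$. We obtain the inequalities of
distributions
\begin{equation}\label{gradient}
0\le (\log g)''+\frac{\gamma_{n}-\rho_{n}}{n^{2}\beta^{2}}
\le n^{2}(\log g)''.
\end{equation}
The case $n=1$ says that $\log g$ is convex. Hence
$s'=-\beta(\log g)''\le 0$. By convexity,
$s(\beta)\ge 2\log g(\beta)-\log g(2\beta)$, and Corollary \ref{renyi}
gives the bound.
\epfv

\begin{thm}\label{rigid}
A unitary boundary condition for which $g(\beta)$ is constant is conformal.
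\end{thm}
\pf
By (\ref{gradient}) and continuity, $\rho_{n}(\beta)=\gamma_{n}$ for all
$n$ and $\beta$.

We first prove (\ref{gluing}) for $b=b_{\beta}$. After rescaling we may
assume that $\beta=2\pi$. Let $P=T-\bar{T}$ and $0<\tau<\pi$. By
(\ref{half-line}),
$$\langle P(\bar{w})P(w)\rangle_{2\pi}=2\Gamma(2i\tau)-2\re \Gamma(2w),$$
which tends to $0$ as $x\to 0$. Let $v\in F$ be homogeneous of spin $j$,
let $z$ be in the upper half of the unit disk, and let $y=\Y(v; z)\one$. By
(\ref{rp2}), the expression
\begin{equation}\label{flux}
\langle b, P(\bar{w})y\rangle=\sum_{n\in \Z}
\big(\langle b, L(n)y\rangle e^{-n\bar{w}}
-\langle b, \bar{L}(n)y\rangle e^{-nw}\big)
\end{equation}
tends to $0$ as $x\to 0$.

Let $y_{k}$ be the term of total degree $k$ in $z, \bar{z}$ in the
expansion (\ref{creation}) of $y$. By the boundedness condition,
$\|y_{k}\|=O((2|z|)^{k})$. Since $b$ has spin $0$, the vector $y_{k}$
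contributes to the $n$-th term of (\ref{flux}) only if $k\ge |n|-|j|$. By
(\ref{gw}), its contribution to each of the two coefficients is at most
$\|b\|_{1}e^{k+|n|}\|y_{k}\|$ times a polynomial in $k$ and $|n|$. So when
$|z|$ is small, the coefficients in (\ref{flux}) decay exponentially in
$|n|$. We can then put $x=0$, and we find that the real-analytic function
$$\sum_{n\in \Z}\langle b, (L(n)-\bar{L}(-n))y\rangle e^{in\tau}$$
vanishes for $0<\tau<\pi$. All its coefficients are therefore $0$. Letting
$z\to 0$, we obtain $\langle b, (L(n)-\bar{L}(-n))v\rangle=0$. This proves
(\ref{gluing}).

It remains to show that $b_{\beta}$ is independent of $\beta$. By
(\ref{gluing}), $b_{\beta}$ is determined by the numbers
$\alpha(\beta)=\langle b_{\beta}, \phi\rangle$, where $\phi$ runs over the
primary vectors of spin $0$. Fix such a vector, with $\dd\phi=\Delta\phi$,
and fix $x_{0}<0$. Put $w_{0}=x_{0}+i\beta/4$ and $q=\kappa|x_{0}|$. The
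Ward identities given by (\ref{gluing}) yield the usual formulas of the
method of images:
\begin{align*}
\langle \phi(w_{0})\rangle_{\beta}&=\alpha(\beta)h(\beta),\qquad
h(\beta)=\Big(\frac{\kappa}{2\sinh q}\Big)^{\Delta},\\
\langle \varepsilon(x-i\beta/4); \phi(w_{0})\rangle_{\beta}
&=-\frac{\kappa^{2}\Delta\sinh^{2}q}{2\pi(\cosh \kappa x+\cosh q)^{2}}\,
\alpha(\beta)h(\beta).
\end{align*}
By Lemma \ref{cluster}, $\alpha$ is continuous. Differentiating the identity
$\int_{0}^{\infty}(\cosh y+\cosh q)^{-1}dy=q/\sinh q$ with respect to $q$,
we find that
\begin{equation}\label{ward}
\int_{-\infty}^{0}\langle \varepsilon(x-i\beta/4); \phi(w_{0})
\rangle_{\beta}\,dx=-\frac{\Delta}{\beta}(q\coth q-1)\,\alpha h
=-\alpha h'.
\end{equation}

Take $u=\pi$ in (\ref{zeta}), and apply the Cauchy-Schwarz inequality to
$\zeta$ and $e(\beta/2; \phi, w_{0})$. This gives
$$\big|\partial_{\beta}\langle \phi(w_{0})\rangle_{\beta, \ell}
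+\langle \E(-\beta/4); \phi(w_{0})\rangle_{\beta, \ell}\big|^{2}
\le K_{\ell}(\beta, \pi)\,
\langle (\theta\phi)(\bar{w}_{0})\phi(w_{0})\rangle_{\beta, \ell}.$$
The last factor is independent of $a$ and remains bounded as
$\ell\to\infty$. Let $\chi\ge 0$ be a test function of $\beta$. Integrating
the square root of this inequality against $\chi$, and using
Lemma \ref{cluster} and Proposition \ref{limit-K}, we obtain
$$\Big|\int \chi\Big((\alpha h)'+\int_{-\infty}^{-a}
\langle \varepsilon(x-i\beta/4); \phi(w_{0})\rangle_{\beta}\,dx\Big)
d\beta\Big|^{2}\le C\int \chi\,k_{a}(\beta, \pi)\,d\beta.$$
Here $C$ is independent of $a$, and the derivative is taken in the sense of
distributions. Since $g$ is constant and $\rho_{n}=\gamma_{n}$, the
description of $\Lambda$ as an Abel sum shows that $k_{a}(\beta, \pi)\to 0$
locally uniformly as $a\to 0$. So (\ref{ward}) gives
$(\alpha h)'-\alpha h'=0$. Since $h$ is smooth and positive, $\alpha$ is
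constant.
\epfv

\section{Infrared limits and compactness}

In this section, we take limits of boundary conditions. Since the data
depend on continuous parameters, it is convenient to take limits along an
ultrafilter.

\begin{prop}\label{limits}
Let $B_{\beta}^{(k)}$, $k\ge 1$, be the boundary states of a sequence of
unitary boundary conditions. Assume that for each $\beta$ the numbers
$g^{(k)}(\beta)$ are bounded above and bounded away from $0$. Then, along
any nonprincipal ultrafilter, $B_{\beta}^{(k)}$ converges in $\mathcal{S}$
for every $\beta$, and the limits are the boundary states of a unitary
boundary condition. Its energy levels are the finite limits of the energy
levels of the given boundary conditions.
\end{prop}
\pf
The limits $B_{\beta}$ exist by Theorem \ref{harnack}. They have spin $0$
and positive vacuum components, and every amplitude
$\A^{(k)}_{\beta, \ell}(X)$ converges to the amplitude defined by
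$B_{\beta}$.

Fix $\ell$. Let $E_{1}^{(k)}\le E_{2}^{(k)}\le \cdots$ be the eigenvalues of
$H^{(k)}$, followed by $+\infty$ if there are finitely many. Using
orthonormal eigenbases, we regard all operators as acting on the space of
square-summable sequences. For every $\beta$, the numbers
$Z^{(k)}(\beta, \ell)$ are bounded, and
$je^{-\beta E_{j}^{(k)}}\le Z^{(k)}(\beta, \ell)$. Hence the limits
$E_{j}\in (-\infty, +\infty]$ exist, and for every $\sigma>0$ the operators
$e^{-\sigma H^{(k)}}$ converge in trace norm. Take the Hilbert space spanned
by the basis vectors with $E_{j}<\infty$, and let $H$ be the diagonal
operator on it with eigenvalues $E_{j}$.

For fixed $v$ and $x$, let
$W_{\sigma}^{(k)}=e^{-\sigma H^{(k)}}v^{O, (k)}(x)e^{-\sigma H^{(k)}}$. By
(\ref{gram}), these operators are bounded in Hilbert-Schmidt norm, so they
have weak limits. Since
$$W_{\sigma}^{(k)}=e^{-\sigma H^{(k)}/2}\,W_{\sigma/2}^{(k)}\,
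e^{-\sigma H^{(k)}/2},$$
they converge in Hilbert-Schmidt norm. The limit is
$e^{-\sigma H}v^{O}(x)e^{-\sigma H}$, where the matrix elements of
$v^{O}(x)$ are the limits of those of $v^{O, (k)}(x)$. Linearity in $v$,
the condition on adjoints and the identities (\ref{duality}) all pass to
the limit.
\epfv

We can now describe the infrared end of an arbitrary boundary flow.

\begin{thm}\label{infrared}
For every unitary boundary condition of a compact unitary conformal field
theory, the limits
$$s_{\infty}=\lim_{\beta\to\infty}s(\beta),\qquad
\mu=\lim_{\beta\to\infty}\frac{\log g(\beta)}{\beta}$$
exist and are finite. The set $\{e^{-\mu\beta}B_{\beta}\;|\;\beta\ge 1\}$ is
relatively compact in $\mathcal{S}$. Each of its limit points as
$\beta\to\infty$ is the boundary state of a conformal boundary condition
with $g=e^{s_{\infty}}$.
\end{thm}
\pf
The first limit exists and is finite by Theorem \ref{entropy}. The
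derivative of $\beta^{-1}\log g(\beta)$ is $-s(\beta)/\beta^{2}$, which is
integrable at infinity. So $\mu$ exists, and
$$\log g(\beta)-\mu\beta=\beta\int_{\beta}^{\infty}\frac{s(y)}{y^{2}}\,dy
\longrightarrow s_{\infty}.$$
By Proposition \ref{basic}, we may replace $B_{\beta}$ by
$e^{-\mu\beta}B_{\beta}$, so that $g(\beta)\to e^{s_{\infty}}$. Relative
compactness then follows from Theorem \ref{harnack}.

Suppose that $\lambda_{k}\to\infty$ and $B_{\lambda_{k}}\to B$. Apply
Proposition \ref{limits} to the rescaled boundary conditions
$B_{\beta}^{(k)}=B_{\lambda_{k}\beta}$. The limit is a unitary boundary
condition whose boundary state at $\beta=1$ is $B$, and whose function $g$
is the constant $e^{s_{\infty}}$. By Theorem \ref{rigid}, it is conformal.
\epfv

Let $\mathfrak{B}\subset \mathcal{S}$ be the set of boundary states of
conformal boundary conditions for $F$.

\begin{thm}\label{compact}
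For every $G>0$, the set $\{B\in \mathfrak{B}\;|\;g\le G\}$ is compact, and
the energy levels of $H_{\ell}$ depend continuously on $B$. If $F$ has any
unitary boundary condition, then $\mathfrak{B}$ is nonempty and $g$ attains
a positive minimum $g_{\min}$ on it. In this case every unitary boundary
condition satisfies
$$s(\beta)\ge \log g_{\min}\qquad \mbox{for all } \beta>0.$$
\end{thm}
\pf
A sequence in $\mathfrak{B}$ with $g\le G$ has a convergent subsequence by
Theorem \ref{harnack}. By Corollary \ref{renyi} and
Proposition \ref{limits}, the limit $B$ defines a unitary boundary condition
with constant boundary state. It satisfies (\ref{gluing}), so
$B\in \mathfrak{B}$. The energy levels are determined by $B$ through
(\ref{partition}). So their limits are the same along all nonprincipal
ultrafilters, which proves continuity. If $F$ has a unitary boundary
condition, then $\mathfrak{B}$ is nonempty by Theorem \ref{infrared}, and
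the minimum exists by compactness. The same theorem gives
$s(\beta)\ge s_{\infty}\ge \log g_{\min}$.
\epfv

\begin{rema}
{\rm No nontrivial flow starts at a minimizer. Indeed, if
$\lim_{\beta\to 0}s(\beta)=\log g_{\min}$, then $s$ is constant. So $g$ is
constant after a shift of the energy, and Theorem \ref{rigid} applies. Note
also that $g_{\min}$ cannot be bounded below in terms of $c$ alone. For the
free boson on a circle of radius $r$, the Dirichlet boundary condition has
$g$ proportional to $r^{-1/2}$.}
\end{rema}

\section{Open-string vertex algebras and $D$-branes}

In this section, we check that conformal boundary conditions in our sense,
and in particular the limits obtained above, satisfy Cardy's condition in
its usual form. We then bound their open-string spectra.

\begin{prop}\label{virasoro}
For a conformal boundary condition, the span $V$ of the eigenvectors of
$H_{\pi}$ is a unitary module for the Virasoro algebra of central charge
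$c$, with generators $L^{O}(n)$ such that $H_{\pi}=L^{O}(0)-\frac{c}{24}$.
Hence for $t>0$,
$$\langle B, e^{-t(\dd-c/12)}B\rangle
=\Tr_{V}\,e^{-(2\pi^{2}/t)(L^{O}(0)-c/24)}.$$
\end{prop}
\pf
We use the standard doubling argument, with $\ell=\pi$. Consider an
amplitude containing $T(w)$ and some other fixed insertions. For small
$\re w<0$, it is a Laurent series in $e^{\kappa w}$. By (\ref{gluing}), the
same series gives, for small $\re w>0$, the amplitude with
$\bar{T}(-\bar{w})$ in place of $T(w)$. The other end is treated in the same
way. So the amplitude extends to a meromorphic function of $w$ with periods
$2\pi$ and $i\beta$. In particular,
$\langle T(w)T(w')\rangle_{\beta, \pi}=G(w-w')$ is elliptic. By its polar
part, found in Section 2,
\begin{equation}\label{elliptic}
G=\frac{c}{12}\wp''+2\langle T\rangle_{\beta, \pi}\,\wp+\mbox{constant}.
\end{equation}

Put $\omega^{O}(x)=\bar{\omega}^{O}(-x)$ for $0<x<\pi$. By (\ref{gram}), the
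inner products of the operators $e(\beta/2; \omega, w)$ are given by
$Z(\beta, \pi)G(\bar{w}-w')$. So these operators extend to a holomorphic
function of period $2\pi$ on the strip $0<\im w<\beta/2$. Their $(j, k)$
matrix elements depend on $\tau$ through $e^{\tau(E_{j}-E_{k})}$. Hence the
$(j, k)$ matrix element of $\omega^{O}(x)$ is a multiple of
$e^{-i(E_{j}-E_{k})x}$, and it vanishes unless $E_{j}-E_{k}\in \Z$. Thus
$$\omega^{O}(x)=\frac{c}{24}-\sum_{n\in \Z}L^{O}(n)e^{inx},$$
where $L^{O}(n)$ is an operator on $V$ which lowers the energy by $n$ and
has adjoint $L^{O}(-n)$.

Integrate $e^{-inw}T(w)$ along the horizontal circles just above and just
below another insertion $T(w')$. The difference is a residue, which is given
by the operator product expansion of $T$ with itself. Let $\Xi$ be the
difference between $[L^{O}(n), \omega^{O}(x')]$ and the form prescribed for
it by the Virasoro relations. The residue computation shows that
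$\Tr\,e^{-\sigma H}\Xi e^{-\sigma H}W=0$ for every product $W$ of operators
$e^{-\sigma' H}$ and $e(\sigma'; \omega, w'')$. The adjoint of
$e^{-\sigma H}\Xi e^{-\sigma H}$ lies in the closed span of such products.
So $\Xi=0$, and the Virasoro relations hold.

Finally, let $Q=L^{O}(0)-\frac{c}{24}$. Regard $Z=Z(\beta, \pi)$ as a
function of $t=2\pi^{2}/\beta$, and let a prime denote $d/dt$. Since $B$ is
independent of $\beta$, the closed channel gives
$\langle T\rangle_{\beta, \pi}=-\kappa^{2}Z'/2Z$ and shows that the mean of
$G$ along a vertical circle is $\kappa^{4}Z''/4Z$. The mean of $G$ along a
horizontal circle is the thermal expectation of $Q^{2}$. By Legendre's
relation, the horizontal mean of $\wp$ is its vertical mean minus $1/\beta$.
So (\ref{elliptic}) gives
\begin{align*}
\Tr\,Qe^{-\beta H}&=\frac{\kappa^{2}}{2}Z'=\Tr\,He^{-\beta H},\\
\Tr\,Q^{2}e^{-\beta H}&=\frac{\kappa^{4}}{4}Z''+\frac{\kappa^{2}}{\beta}Z'
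=\Tr\,H^{2}e^{-\beta H}.
\end{align*}
Differentiating the first identity in $\beta$ gives
$\Tr\,QHe^{-\beta H}=\Tr\,H^{2}e^{-\beta H}$. Hence
$\Tr\,(Q-H)^{2}e^{-\beta H}=0$, that is, $Q=H$. The last assertion is now
(\ref{partition}).
\epfv

\begin{cor}\label{count}
Let $V=\coprod_{h}V_{(h)}$ be the open-string space of a conformal boundary
condition for $F$, for example, an open-string vertex algebra as in
Remark \ref{osva}. Then for all $h\ge 0$,
$$\sum_{h'\le h}\dim V_{(h')}\le C_{F}^{2}\,g^{2}
\exp\left(2\pi\sqrt{\frac{c}{6}\Big(h+\frac{c}{8}\Big)}\right).$$
In particular, the number of relevant and marginal boundary fields of a
$D$-brane is at most $g^{2}$ times a constant depending only on $F$.
\end{cor}
\pf
By Proposition \ref{virasoro} with $t=2\pi^{2}/\beta$ and
Theorem \ref{harnack},
$$\Tr_{V}\,e^{-\beta L^{O}(0)}\le C_{F}^{2}\,g^{2}
\exp\left(\frac{\pi^{2}c}{6\beta}+\frac{c\beta}{8}\right).$$
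The sum of the dimensions is at most $e^{\beta h}$ times this trace. Now
minimize over $\beta$.
\epfv

\begin{rema}
{\rm Theorem \ref{harnack} also bounds every bulk one-point function of a
$D$-brane by its mass:
$$|\langle B, v\rangle|\le C_{F}\,e^{\pi^{2}c/12}\,\|e^{\dd}v\|\,g.$$
So if charges are given by finitely many such one-point functions and lie
in a lattice, the branes of bounded mass carry only finitely many charges.
Moreover, tensor products and mirror images of compact unitary conformal
field theories again satisfy Definition \ref{bulk}. By folding, our results
therefore apply to line defects, interfaces and junctions of such theories.}
\end{rema}

\end{document}
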